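\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{mainThm}{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
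\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Special cycles and component groups]{Special cycles and component groups of orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura varieties, special cycles, Picard--Lefschetz formula, Griffiths groups}

\begin{abstract}
We apply the Picard--Lefschetz formula to the Shimura varieties of $\SO(2n-1,2)$ at a prime where the group is not split. For every $n\ge2$ we prove an explicit reciprocity law: the ramification of the Abel--Jacobi classes of Kudla's special cycles of codimension $n$ is measured by the Fourier coefficients of a theta lift from the definite inner form. We deduce that a non-zero central value of a symplectic $L$-function of degree $2n$ produces special cycles with non-zero Abel--Jacobi class, under conditions on the Galois image. In particular, in every odd dimension greater than one there are homologically trivial combinations of special cycles of infinite order modulo algebraic equivalence.
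\end{abstract}
\maketitle

\section{Introduction}
This paper concerns Kudla's special cycles of codimension $n$ on orthogonal Shimura varieties of dimension $2n-1$. We work at a prime where the special fibre has only ordinary double points, so that the Picard--Lefschetz formula relates the cohomology to algebraic modular forms, as in van Hoften's work \cite{vH} on paramodular Siegel threefolds. Theorem \ref{thm:rec} is an explicit reciprocity law for these cycles. Theorem \ref{thm:nv} uses it to pass from a non-zero central $L$-value to a non-zero cycle, and Theorem \ref{thm:griff} is the resulting statement about Griffiths groups.

\subsection{The reciprocity law}
Suppose that a variety $X/\Q_p$ of dimension $2n-1$ has a regular model whose special fibre has only ordinary double points. Following \cite{vH}, we call the span of the vanishing cycles modulo the image of monodromy the \emph{component group}. It is a subgroup of $H^1(I_p,H^{2n-1}(\Xb,\Z_\ell(n)))$, where $I_p$ is the inertia group. For modular curves and paramodular threefolds one wants it to vanish, because this leads to level lowering. For a Shimura curve at a prime dividing the discriminant it is large. Bertolini and Darmon \cite{BD} showed that the image of a Heegner point in it is a toric period on a definite quaternion algebra. We will prove the analogue of their law in all dimensions.

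Let $(V_0,Q_0)$ be a positive definite quadratic space over $\Q$ of dimension $2n+1$, with $n\ge2$, and let $G_0=\SO(V_0)$. Let $K=\prod K_v\subset G_0(\A_f)$ be the image of a compact open subgroup of $\GSpin(V_0)(\A_f)$. We call an odd prime $p$ \emph{good} if $K^p$ is neat and $K_p$ is the stabiliser of a self-dual lattice $\Lambda_0$, and we take $K$ small enough that almost all primes are good. Let $\cO$ be the ring of integers of a finite extension $E/\Q_\ell$, with $\ell$ odd and maximal ideal $\lambda$. We fix an isomorphism $\overline{\Q}_\ell\cong\mathbb C$. For a function $f$ on $\fS=G_0(\Q)\backslash G_0(\A_f)/K$ and a $K$-invariant Schwartz function $\varphi$ on $V_0(\A_f)^n$, put
\[
a_f(T,\varphi)=\sum_{h\in\fS}f(h)\sum_{x\in V_0^n,\ Q_0(x)=T}\varphi(h^{-1}x),
\]
where $Q_0(x)$ is the moment matrix of $x$. These are the Fourier coefficients of the genus $n$ theta lift of $f$.

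Let $p\ne\ell$ be good. There is a unique quadratic space $V$ of signature $(2n-1,2)$ that is isometric to $(V_0,p^{-1}Q_0)$ at all finite places other than $p$. The group $\SO(V)$ is not split at $p$, and a maximal lattice $L\subset V_p$ has $L^\vee/L\cong\Z/p$. Let $X=X^{(p)}$ be the Shimura variety of $\SO(V)$ whose level is $K^p$ away from $p$ and the discriminant kernel of $L$ at $p$. For $T$ positive definite of size $n$ and $\varphi^p$ a $K^p$-invariant $\cO$-valued Schwartz function on $V(\A_f^p)^n=V_0(\A_f^p)^n$, let
\[
Z(T,\varphi^p)\in\operatorname{CH}^n(X)\otimes\cO
\]
be Kudla's special cycle \cite{Ku97} for the function $\varphi^p\otimes\mathbf 1_{(L^\vee)^n}$. We call a cycle $Z$ \emph{homologically trivial} if its class in $H^{2n}(\Xb,\cO(n))$ is zero. It then has an Abel--Jacobi class $\AJ(Z)\in H^1(\Q,H^{2n-1}(\Xb,\cO(n)))$.

We also need a Schwartz function at $p$. For a tuple $z=(z_1,\dots,z_g)$ in a quadratic space over $\F_p$, put
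\begin{equation}\label{eq:w}
w(z)=\prod_{i=1}^{j}(1-p^i)\quad\text{if $z$ spans a totally isotropic subspace of dimension $g-j$,}
\end{equation}
and put $w(z)=0$ if the span is not totally isotropic. Extend $\Lambda_0/p\Lambda_0$ to a non-split quadratic space $\Lambda_0/p\Lambda_0\perp\F_p\bv$, and define
\[
\Phi_p(x)=\mathbf 1_{\Lambda_0^n}(x)\sum_{\mu\in\F_p^n}w(\bar x_1+\mu_1\bv,\dots,\bar x_n+\mu_n\bv).
\]

\begin{mainThm}\label{thm:rec}
Let $f:\fS\to\cO$ be an eigenform for the Hecke algebra at $p$, with Satake parameters $\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}$, and put $R_p(U)=\prod_i\bigl(U-p^{1/2}(\alpha_i+\alpha_i^{-1})\bigr)$. Suppose that $R_p(1+p)\in\lambda^m$. Then there is an $\cO$-linear map
\[
\zeta_f:H^1(I_p,H^{2n-1}(\Xb,\cO(n)))\longrightarrow\cO/\lambda^m
\]
such that every homologically trivial cycle $Z=\sum_iZ(T_i,\varphi_i^p)$ satisfies
\[
\zeta_f(\AJ(Z)|_{I_p})\equiv R_p'(1+p)\sum_ia_f(pT_i,\varphi_i^p\otimes\Phi_p)\pmod{\lambda^m}.
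\]
The class $\AJ(Z)|_{I_p}$ lies in the component group, where $\zeta_f$ is given by the explicit formula of Corollary \ref{cor:zeta}.
\end{mainThm}

\begin{Rem}
For $n=2$ a law of this kind is due to Sweeting \cite{Sw}, following Wang's study of quaternionic Siegel threefolds \cite{Wang}. For diagonal cycles on unitary Shimura varieties there is the first reciprocity law of \cite{LTXZZ}, which Peng \cite{Peng} combined with the theta correspondence. From these works we take the strategy of computing ramification by intersecting with supersingular components. The weights \eqref{eq:w} are of the type that occurs in the work of Li--Zhang \cite{LiZhang}. Our main new ingredient is an explicit rational equivalence inside the supersingular locus (Proposition \ref{prop:relation}). It produces $\zeta_f$, and the derivative $R_p'(1+p)$, without any knowledge of the cohomology of the special fibre. This is why Theorem \ref{thm:rec} needs no hypothesis on a Galois representation.
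\end{Rem}

\subsection{Non-vanishing of special cycles}
Kudla \cite{Ku04} expects special cycles of codimension $n$ to play the role of Heegner points for symplectic motives of rank $2n$. A basic question is whether they can be non-zero at all after projection to such a motive. For unitary groups, Li and Liu \cite{LL} answer this using heights. For orthogonal groups we know of no answer in the literature when $n>2$.

Let $\sigma$ be an automorphic representation of $G_0$ with $\sigma_\infty$ trivial and $\sigma^K\ne0$, whose transfer $\pi$ to $\GL_{2n}$ is cuspidal. Let $\rho:G_\Q\to\GL_{2n}(\cO)$ be its Galois representation, normalised so that an arithmetic Frobenius at $p$ has eigenvalues $p^{1/2}\alpha_i^{\pm1}$. Let $\chi_\ell$ be the cyclotomic character.

\begin{mainThm}\label{thm:nv}
Suppose that $L(\frac12,\pi)\ne0$, that $\ell>2n$, and that:
\begin{enumerate}[label=(\roman*)]
\item $\bar\rho$ is absolutely irreducible;
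\item some element of the commutator subgroup of $\bar\rho(G_\Q)$ does not have eigenvalue $1$;
\item for some $g\in G_\Q$, no quotient of two eigenvalues of $\bar\rho(g)$ equals $\bar\chi_\ell(g)$;
\item every open subgroup of $\rho(G_\Q)$ contains an element having $1$ as a simple eigenvalue.
\end{enumerate}
After enlarging $E$, the following holds for all $p$ in a set of primes of positive density. There is a homologically trivial special cycle $Z=Z(T,\varphi^p)$ on $X^{(p)}$ such that $\AJ(Z)$ is a non-torsion element of $H^1(\Q,H^{2n-1}(\Xb,\cO(n))_\fm)$, where $\fm$ is the maximal ideal of the Hecke algebra attached to $\bar\rho$. Moreover $Z$ is not algebraically equivalent to zero in $\operatorname{CH}^n(X_{\overline\Q})\otimes E$.
\end{mainThm}

\begin{Rem}
Conditions (i)--(iv) hold for almost all $\ell$ when $\rho=\operatorname{Sym}^{2n-1}(T_\ell A)(1-n)$, with $A/\Q$ an elliptic curve without complex multiplication. Indeed, by Serre's open image theorem we may use $-1$ for (ii) and a scalar for (iii). For (iv) we use $\diag(z^{n-1},z^n)$, which acts with eigenvalues $1,z,\dots,z^{2n-1}$.
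\end{Rem}

\begin{mainThm}\label{thm:griff}
For every $n\ge2$ and every $V_0$ there is a level $K$ with the following property. For all $p$ in a set of primes of positive density, some rational combination of special cycles on $X^{(p)}$ is homologically trivial and has infinite order in the Griffiths group of $X^{(p)}_{\overline\Q}$.
\end{mainThm}

\begin{Rem}
These results fall short of Kudla's expected height formula. We do not start from a given representation with $L'(\frac12)\neq0$: our cycles belong to representations congruent to $\pi$. Theorems \ref{thm:nv} and \ref{thm:griff} use Arthur's classification, as does \cite{vH}, and they share its dependence on the twisted weighted fundamental lemma. Theorem \ref{thm:rec} does not use it.
\end{Rem}

\subsection{Overview of the paper}
In Section \ref{sec:hecke} we compute two Hecke operators. Section \ref{sec:models} describes the integral model and the divisors on its supersingular components, and Section \ref{sec:PL} recalls the Picard--Lefschetz formula. The map $\zeta_f$ is constructed in Section \ref{sec:comp}. In Section \ref{sec:theta} we show that the coefficients in Theorem \ref{thm:rec} can be given a valuation bounded independently of $p$. The main theorems are proved in Section \ref{sec:proofs}.

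\section{Algebraic modular forms}\label{sec:hecke}
Here we collect the local computations on the definite group. We write
\[
[j]=\frac{p^j-1}{p-1},\qquad N_j=\prod_{i=1}^j(1+p^i).
\]
A quadratic space of dimension $2j+1$ over $\F_p$ has $p^{2j}$ isotropic vectors and $N_j$ \emph{Lagrangians}, that is, maximal totally isotropic subspaces.

\subsection{Neighbours}
Let $\Lambda,\Lambda'\subset V_{0,p}$ be self-dual lattices. We call $\Lambda'$ a \emph{$k$-neighbour} of $\Lambda$ if $p\Lambda'\subset\Lambda$ and the image $I(\Lambda,\Lambda')$ of $p\Lambda'$ in $\Lambda/p\Lambda$ has dimension $k$. Equivalently, in a suitable hyperbolic basis of $\Lambda$, the lattice $\Lambda'$ is obtained by multiplying $k$ isotropic basis vectors by $p^{-1}$ and their duals by $p$. The relation is symmetric. The stabiliser of the pair surjects onto the stabiliser of $I(\Lambda,\Lambda')$ in $\SO(\Lambda/p\Lambda)$. Each isotropic line $e\subset\Lambda/p\Lambda$ comes from a unique $1$-neighbour $\Lambda^e$.

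Let $T_k=T_k^{(n)}$ be the operator that sums over $k$-neighbours. We identify it with its Satake transform, a polynomial in the $\xi_i=p^{1/2}(\alpha_i+\alpha_i^{-1})$.

\begin{Lem}\label{lem:recursion}
With $T_k^{(n-1)}=0$ unless $0\le k\le n-1$, we have
\[
T_k^{(n)}=p^{n-1}\xi_nT_{k-1}^{(n-1)}+p^kT_k^{(n-1)}+p^{k-2}(p^{2(n-k+1)}-1)T_{k-2}^{(n-1)}.
\]
\end{Lem}
\begin{proof}
Write $\Lambda_0=\Z_pv\oplus\Lambda_1\oplus\Z_pv^*$ with $v,v^*$ a hyperbolic pair, and let $V_1=\Lambda_1[1/p]$. For $b\in V_1$ let $u(b)$ fix $v$, send $x\in V_1$ to $x-(x,b)v$, and send $v^*$ to $v^*+b-Q_0(b)v$. By the Iwasawa decomposition, every self-dual lattice is uniquely of the form
\[
\Lambda'=u(b)(\Z_pp^sv\oplus\Lambda_1'\oplus\Z_pp^{-s}v^*),\qquad b\in V_1/p^s\Lambda_1',
\]
with $\Lambda_1'$ self-dual. If $p\Lambda'\subset\Lambda_0$ then $|s|\le1$ and $\Lambda_1'$ is a $j$-neighbour of $\Lambda_1$ for some $j$.

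For $s=-1$ the remaining condition is $b=0$. For $s=1$ it is $b\in\Lambda_1/p\Lambda_1'$, which gives $p^{2n-1}$ choices. In both cases $\Lambda'$ is a $(j+1)$-neighbour, and together they contribute $p^{n-1/2}(\alpha_n+\alpha_n^{-1})T_j^{(n-1)}$.

For $s=0$ the condition is that $pb$ is an isotropic vector of $I^\perp\subset\Lambda_1'/p\Lambda_1'$, where $I=I(\Lambda_1',\Lambda_1)$. The $p^j$ vectors of $I$ give $j$-neighbours. The other $p^j(p^{2(n-1-j)}-1)$ give $(j+2)$-neighbours.
\end{proof}

\subsection{Two Hecke operators}
Define $b_0=0$ and $b_{j+1}=(p^{j+1}-1)b_j+[j+1]N_j$, and put
\[
\mathsf A=\sum_{k=0}^n(-1)^kN_{n-k}T_k,\qquad\mathsf B=\sum_{k=0}^n(-1)^kb_{n-k}T_k.
\]
\begin{Prop}\label{prop:satake}
We have $\mathsf A=p^{n(n-1)/2}R_p(1+p)$ and $\mathsf B=p^{n(n-1)/2}R_p'(1+p)$.
\end{Prop}
\begin{proof}
Define polynomials by $c_0=1$ and $c_{j+1}(U)=p^jUc_j(U)-(p^{2j}-1)c_{j-1}(U)$. Expand $\sum_k(-1)^kc_{n-k}T_k^{(n)}$ using Lemma \ref{lem:recursion}. With $j=n-1-k$, the coefficient of $(-1)^kT_k^{(n-1)}$ is
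\[
p^k\bigl(c_{j+1}+(p^{2j}-1)c_{j-1}\bigr)-p^{n-1}\xi_nc_j=p^{n-1}(U-\xi_n)c_j.
\]
By induction on $n$, the sum is $p^{n(n-1)/2}R_p(U)$. The definitions give
\begin{align*}
N_{j+1}+(p^{2j}-1)N_{j-1}&=p^j(1+p)N_j,\\
b_{j+1}+(p^{2j}-1)b_{j-1}&=p^j(1+p)b_j+p^jN_j.
\end{align*}
Hence $c_j(1+p)=N_j$ and $c_j'(1+p)=b_j$.
\end{proof}

\section{Integral models of orthogonal Shimura varieties}\label{sec:models}
We now recall the integral model of $X$ and its supersingular locus from \cite{MP,AGHM,HP}; see also \cite{Oki}. We then study divisors on the supersingular components.

\subsection{Singularities}
We have $L=L_0\perp\langle\epsilon p\rangle$, where $\epsilon$ is a unit and $L_0$ is self-dual and non-split. Let $V^\sharp=V\perp\Q x^\sharp$, where $Q(x^\sharp)$ is a positive rational number in $-\epsilon p\Z_p^{\times2}$. Then $L\perp\Z_px^\sharp$ has index $p$ in a self-dual lattice $L^\sharp$. The Shimura variety of $L^\sharp$ has a smooth model $\cX^\sharp$ over $\Z_{(p)}$, which carries a Kuga--Satake abelian scheme. Here and below we use the $\GSpin$ stacks at a level containing $\widehat\Z^\times$, and divide by their automorphism group $\{\pm1\}$.

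The model $\cX$ of $X$ classifies points of $\cX^\sharp$ together with a special endomorphism $x^\sharp$ whose prime-to-$p$ realisation is prescribed. By \cite{MP} and \cite[\S4.4]{AGHM}, it is \'etale locally isomorphic to the quadric $Q=0$ in $\mathbb P(L)$. So $\cX$ is regular, and $Y=\cX\otimes\overline\F_p$ is smooth outside a finite set $\Sigma$ of \emph{nodes}. At a node, $\cX$ is defined by setting a non-degenerate quadratic form in $2n$ variables equal to $p$. A point is a node exactly when the de Rham realisation of $x^\sharp$ spans the Hodge line $\omega$.

\subsection{Supersingular loci}\label{sec:ss}
At a supersingular point of $\cX^\sharp$, the special quasi-endomorphisms form the space $(V_0,p^{-1}Q_0)\perp\Q x^\sharp$. Let $\cN^\sharp$ be the Rapoport--Zink space of $L^\sharp$ modulo $p^\Z$; it has two connected components. For a special quasi-endomorphism $x$, let $\cZ(x)\subset\cN^\sharp$ be the locus where $x$ is integral. By the uniformisation theorem of \cite{HP}, the completion of $\cX$ along its supersingular locus is
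\begin{equation}\label{eq:unif}
G_0(\Q)\backslash\cZ(x^\sharp)\times G_0(\A_f^p)/K^p.
\end{equation}

For a self-dual lattice $\Lambda\subset V_{0,p}$, put $\Lambda^\sharp=\Lambda\oplus\Z_pp^{-1}x^\sharp$. The form $pQ$ makes
\[
\Omega=\Lambda^\sharp/p\Lambda^\sharp=\Lambda/p\Lambda\perp\F_p\bv
\]
a non-split quadratic space of dimension $2n+2$, where $\bv$ is the class of $p^{-1}x^\sharp$. For a totally isotropic $I\subset\Omega$, let $S_{\Lambda,I}\subset\cN^\sharp$ be the locus where the preimage of $I$ in $\Lambda^\sharp$ is integral. Put $S_\Lambda=S_{\Lambda,0}$, which lies in $\cZ(x^\sharp)$.

\begin{Prop}[Howard--Pappas \cite{HP}, Li--Zhu \cite{LiZhu}]\label{prop:HP}
The scheme $S_{\Lambda,I}$ is reduced. It is isomorphic to the variety of Lagrangians $\cL\subset\Omega\otimes\overline\F_p$ that contain $I$ and satisfy $\dim(\cL\cap\Fr\cL)=n$. It is smooth and projective of dimension $n-\dim I$. It has two connected components, one in each family of Lagrangians and one in each component of $\cN^\sharp$. A vector $x$ is integral at $\cL$ if and only if $x\in\Lambda^\sharp$ and $\bar x\in\cL$.
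\end{Prop}

It follows that $S_\Lambda$ meets $S_{\Lambda'}$ only if $\Lambda'$ is a $k$-neighbour of $\Lambda$ for some $k$. The scheme-theoretic intersection is then $S_{\Lambda,I(\Lambda,\Lambda')}$.

By a \emph{component} we will mean a connected component $S$ of some $S_\Lambda$. Through \eqref{eq:unif}, each element of $\fS$ gives two components with finite unramified maps $S\to Y$. We view a function on $\fS$ as a function of these components. Sums over the components through a point are always taken in the uniformising space, so they run over branches.

\begin{Lem}
The nodes on a component $S\subset S_\Lambda$ correspond bijectively to the Lagrangians $y\subset\Lambda/p\Lambda$. The node attached to $y$ is the unique $\cL\in S$ containing $y$.
\end{Lem}
\begin{proof}
Let $\mathbb L\subset\Lambda^\sharp\otimes W(\overline\F_p)$ be the preimage of $\cL$. In the dictionary of \cite{HP}, the Hodge line is the image of $p(\mathbb L+\Fr\mathbb L)$. So $\cL$ is a node if and only if $\bv\in\cL+\Fr\cL$, that is, $\cL\cap\Fr\cL\subset\bv^\perp$. Since $\bv$ is anisotropic, $\cL\cap\bv^\perp$ has dimension $n$. The condition therefore says that $\cL\cap\bv^\perp$ is stable under $\Fr$.
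\end{proof}
We use the same letter $y$ for the Lagrangian and for the node.

\subsection{Divisors}
Let $S\subset S_\Lambda$ be a component. Let $h$ be the restriction to $S$ of the very ample generator of the Picard group of its family of Lagrangians. For an isotropic line $e\subset\Omega$, let $D_e=S\cap S_{\Lambda,e}$, a smooth divisor.

\begin{Lem}\label{lem:plucker}
For every totally isotropic subspace $y\subset\Omega$ of dimension $n$, the divisor $\sum_{e\subset y}D_e$ has class $h$.
\end{Lem}
\begin{proof}
The locus $\{\cL\cap y\ne0\}$ is a Schubert divisor in the family of Lagrangians, so its class is the generator. We claim that $J=\cL\cap y$ is defined over $\F_p$ for every $\cL\in S$.

Over $\overline\F_p$ the space $y$ lies in two Lagrangians $y^\pm$, which $\Fr$ exchanges because $\Omega$ is non-split. Label them so that $\dim(\cL\cap y^+)=\dim J+1$ and $\cL\cap y^-=J$. Then $\Fr\cL\cap y^+=\Fr J$. The hyperplane $\cL\cap\Fr\cL$ of $\cL$ meets $y^+$ in dimension at least $\dim J$, so it contains $\Fr J$. Hence $\Fr J=J$.

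The Schubert divisor thus restricts to $S$ as $\mu\sum_{e\subset y}D_e$ for some $\mu\ge1$; the multiplicities agree by symmetry. Choose a totally isotropic $I$ of dimension $n-1$ with $I\cap y^\perp=0$. The curve $S\cap S_{\Lambda,I}$ consists of all Lagrangians in the family that contain $I$, so it has degree one. It meets the divisor in the single point containing $I+(y\cap I^\perp)$. Therefore $\mu=1$.
\end{proof}

\begin{Prop}\label{prop:degree}
Let $x_1,\dots,x_n$ be non-zero special quasi-endomorphisms. The intersection number of the divisors $\cZ(x_1),\dots,\cZ(x_n)$ on $S$ is $w(\bar x_1,\dots,\bar x_n)$ if all $x_i\in\Lambda^\sharp$, and is zero otherwise.
\end{Prop}
\begin{proof}
Each $\cZ(x)$ is a Cartier divisor, possibly empty, with conormal bundle $\omega$. Indeed, the Grothendieck--Messing obstruction to lifting $x$ is a surjection from $\omega$ onto the conormal bundle; see \cite{HM}. By Proposition \ref{prop:HP}, the divisors have no common point on $S$ unless the $x_i$ lie in $\Lambda^\sharp$ and the $\bar x_i$ span a totally isotropic space $I$.

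Suppose this holds, with $\dim I=n-j$. The divisors attached to a basis of $I$ cut out the reduced scheme $S_I=S\cap S_{\Lambda,I}$, of dimension $j$. The other $j$ divisors contain $S_I$. So the intersection number is the degree of $(-c_1(\omega))^j$ on $S_I$.

For $e\subset y$, each plane between $e$ and $y$ contains $p$ lines other than $e$. Applying Lemma \ref{lem:plucker} to $S$ and to $D_e$ gives
\[
-c_1(\omega)|_{D_e}=D_e|_{D_e}=\Bigl(h-\sum_{e'\subset y,\ e'\ne e}D_{e'}\Bigr)\Big|_{D_e}=(1-p)h|_{D_e}.
\]
The same identity holds on $S$, because $S$ is itself a divisor of this kind for the lattice obtained by adding a hyperbolic plane to $L^\sharp$. Lemma \ref{lem:plucker} and induction show that $h^j$ has degree $[j][j-1]\cdots[1]$ on $S_I$. Finally, $(1-p)^j[j]\cdots[1]=\prod_{i=1}^j(1-p^i)$.
\end{proof}

\section{The Picard--Lefschetz formula}\label{sec:PL}
We put $d=2n-1$ and follow \cite[Exp.~XV]{SGA7} and \cite[\S6]{vH}. By \cite[Cor.~4.6]{LS}, the nearby cycles on $Y$ compute the cohomology of $\Xb$, with or without compact supports.

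\subsection{The exact sequence}
The vanishing cycle complex is supported on $\Sigma$ and concentrated in degree $d$. Its stalk at $y$ maps isomorphically to $H^{2n}_y(Y,\cO)$.

Let $\widetilde Y\to Y$ be the blow-up of the nodes. The exceptional divisor over $y$ is a smooth quadric of dimension $2n-2$; let $A_y,B_y$ be the classes of its two rulings. Since the quadric has no odd cohomology, pullback identifies $H^{2n}_y(Y,\cO(n))$ with its primitive cohomology $\cO\cdot(A_y-B_y)$. For the same reason $H^{2n}_c(Y)\to H^{2n}_c(\widetilde Y)$ is injective. With these generators we obtain an exact sequence
\begin{equation}\label{eq:exact}
H^d(\Xb,\cO(n))\xrightarrow{\ \alpha\ }\cO^\Sigma\xrightarrow{\ \gamma\ }H^{2n}(Y,\cO(n))\longrightarrow H^{2n}(\Xb,\cO(n)).
\end{equation}
There are similar sequences with compact supports and with coefficients $\cO/\lambda^m$.

If a component $S$ passes through $y$, its projectivised tangent space $P_{S,y}$ belongs to one of the rulings. We put
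\[
\eps(S,y)=(A_y-B_y)\cdot P_{S,y}\in\{\pm1\}.
\]
Pulling back to the blow-up of $S$ at its nodes gives
\begin{equation}\label{eq:deg}
\deg(\gamma(z)|_S)=\sum_{y\in S}\eps(S,y)z(y)\qquad(z\in\cO^\Sigma).
\end{equation}

For an isotropic line $e\subset\Lambda/p\Lambda$, let $S^e$ be the component of $S_{\Lambda^e}$ that contains $D_e\subset S$. Since $S\cap S^e=D_e$ as schemes, the tangent spaces at a node $y\in D_e$ meet in dimension $n-1$. They therefore lie in opposite rulings, and
\begin{equation}\label{eq:sign}
\eps(S^e,y)=-\eps(S,y),\qquad P_{S,y}-P_{S^e,y}=(-1)^{n-1}\eps(S,y)(A_y-B_y).
\end{equation}
Two components through $y$ whose lattices are $k$-neighbours are joined by a chain of $k$ such steps. Their signs therefore differ by $(-1)^k$.

\subsection{The action of inertia}
Define $\delta_y\in H^d_c(\Xb,\cO(n-1))$ by $\langle a,\delta_y\rangle=\alpha(a)(y)$ in the usual way, as the class supported at $y$ that is dual to our generator. Put $\beta(z)=\sum_yz(y)\delta_y$. Inertia acts on cohomology through $\Z_\ell(1)$; let $\tau$ be a generator.

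Since $\cX$ is regular, the Picard--Lefschetz formula says that the variation of $\tau$ is $\eta\beta$ for a unit $\eta$. This unit is the same at all nodes, because the singularities are isomorphic. Thus $\tau-1=\eta\beta\alpha$. We identify $H^1(I_p,H^d)$ with $H^d/(\tau-1)H^d$ and suppress Tate twists.

\begin{Lem}\label{lem:residue}
Let $Z$ be a homologically trivial cycle whose class extends to $c\in H^{2n}(\cX,\cO(n))$. Then $c|_Y=\gamma(z)$ for some $z\in\cO^\Sigma$, and $\AJ(Z)|_{I_p}=\pm\eta\beta(z)$ with a universal sign.
\end{Lem}
\begin{proof}
The existence of $z$ follows from \eqref{eq:exact}. The vanishing cycle complex is the cone of $\cO\to R\Psi\cO$. So $z$ is represented by a cochain $b$ of degree $d$ in $R\Gamma(Y,R\Psi\cO)$ whose coboundary comes from $Y$ and represents $c|_Y$. The cohomology of inertia is computed by the fibre of $\tau-1$. In that complex $(db,0)$ is cohomologous to $\pm(0,(\tau-1)b)$. By definition, $(\tau-1)b$ represents the variation of $z$.
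\end{proof}

\section{The component group}\label{sec:comp}
In this section we construct $\zeta_f$. The task is to show that an explicit element of $\cO^\Sigma$ lies in the image of $\alpha$ modulo $\lambda^m$.

\subsection{A rational equivalence}
For $r\in\cO^\Sigma$, a component $S\subset S_\Lambda$ and an isotropic line $e\subset\Lambda/p\Lambda$, put
\[
(\partial r)(S)=\sum_{y\in S}\eps(S,y)r(y),\qquad r(S,e)=\sum_{y\in D_e}\eps(S,y)r(y).
\]
Define an operator $\mathsf t$ on $\cO^\Sigma$ by
\[
(\mathsf tr)(y)=\frac12\sum_{S\ni y}\ \sum_{e\subset y}\eps(S,y)\,r(S,e).
\]
On each $S$ choose a divisor $H_S$ of class $h$ that avoids the nodes. It is a proper cycle in the smooth locus of $Y$, so it has a class in $H^{2n}_c(Y,\cO(n))$.

\begin{Prop}\label{prop:relation}
For every $r\in\cO^\Sigma$ we have
\[
\gamma(\mathsf tr)=(-1)^{n-1}\sum_S(\partial r)(S)\,[H_S]\quad\text{in }H^{2n}_c(Y,\cO(n)).
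\]
\end{Prop}
\begin{proof}
Multiply the relation of Lemma \ref{lem:plucker} for the node $y$ by $\eps(S,y)r(y)$, and sum over $y\in S$. This gives $(\partial r)(S)H_S\sim\sum_er(S,e)D_e$. Pull it back to the blow-up of $S$ at its nodes, push it forward to $\widetilde Y$, and sum over $S$. Writing $\widetilde D_e$ for the strict transform, we find
\[
\sum_S(\partial r)(S)[H_S]=\sum_{(S,e)}r(S,e)\Bigl([\widetilde D_e]+\sum_{y\in D_e}P_{S,y}\Bigr).
\]
Replacing $S$ by $S^e$ while keeping the divisor $D_e$ is an involution on the set of pairs $(S,e)$. By \eqref{eq:sign} it changes the sign of $r(S,e)$. The terms $[\widetilde D_e]$ therefore cancel. What remains is
\[
\frac12\sum_{(S,e)}r(S,e)\sum_{y\in D_e}(P_{S,y}-P_{S^e,y})=(-1)^{n-1}\sum_y(\mathsf tr)(y)(A_y-B_y).
\]
This proves the identity on $\widetilde Y$, and hence on $Y$.
\end{proof}

\subsection{Old forms}
For a function $f$ on $\fS$, put $r_f(y)=\sum_{S\ni y}\eps(S,y)f(S)$. For the standard pairing on $\cO^\Sigma$, equation \eqref{eq:deg} gives
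\begin{equation}\label{eq:adj}
\langle z,r_f\rangle=\sum_Sf(S)\deg(\gamma(z)|_S).
\end{equation}

\begin{Prop}\label{prop:old}
We have $\partial r_f=\mathsf Af$ and $\mathsf tr_f=r_{\mathsf Bf}$.
\end{Prop}
\begin{proof}
Both are identities between locally finite operators. We may check them in one connected component of $\cN^\sharp$, where components correspond to self-dual lattices. We take $f$ to be the indicator function of a single lattice $\Lambda$.

Let $\Lambda'$ be a $k$-neighbour of $\Lambda$, and let $I=I(\Lambda',\Lambda)$. The nodes common to $\Lambda$ and $\Lambda'$ are the $N_{n-k}$ Lagrangians of $\Lambda'/p\Lambda'$ that contain $I$. At each of them the two signs differ by $(-1)^k$. This proves the first identity.

For the second, fix a node $y$. All sums below run over the lattices $\Lambda'$ through $y$ that are $k$-neighbours of $\Lambda$ for some $k\ge0$. For such a lattice put
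\[
j=n-k,\qquad i=\dim(y\cap I),\qquad s=(-1)^k\eps(\Lambda',y).
\]
There are $[i]$ lines $e\subset y\cap I$. There are $p^i[j]$ lines $e\subset y\cap I^\perp$ not contained in $I$. The number of Lagrangians containing $I+e$ is $N_j$ for a line of the first kind, $N_{j-1}$ for a line of the second kind, and zero for any other line in $y$. Hence
\[
(\mathsf tr_f)(y)=\frac12\sum s\bigl([i]N_j+p^i[j]N_{j-1}\bigr).
\]

Suppose that $e$ is of the second kind. Then $(\Lambda')^e$ is a $(k+1)$-neighbour of $\Lambda$ through $y$, and the line leading back to $\Lambda'$ is of the first kind. To see this, move $e$ to a coordinate line using the stabiliser of $(\Lambda,\Lambda')$. The same argument gives the inverse construction. This bijection preserves $s$, so for every sequence $(g_j)$ we have
\begin{equation}\label{eq:tele}
\sum s\,[i]\,g_j=\sum s\,p^i[j]\,g_{j-1}.
\end{equation}
Taking $g_j=N_j$ gives $(\mathsf tr_f)(y)=\sum s[i]N_j$.

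Now take $g_j=(p-1)b_j+N_j$. This sequence satisfies $[j]g_{j-1}=b_j$. Since $p^i=1+(p-1)[i]$, equation \eqref{eq:tele} becomes $\sum s[i]N_j=\sum s\,b_j$. The last sum is $r_{\mathsf Bf}(y)$.
\end{proof}

\begin{Cor}\label{cor:zeta}
Let $f$ be as in Theorem \ref{thm:rec}. There is a linear map $\zeta:H^1(I_p,H^d(\Xb,\cO(n)))\to\cO/\lambda^m$ such that
\[
\zeta(\beta(z))=R_p'(1+p)\,\langle z,r_f\rangle\qquad\text{for all }z\in\cO^\Sigma.
\]
\end{Cor}
The map $\zeta_f$ will be a unit multiple of $\zeta$.
\begin{proof}
By Propositions \ref{prop:satake} and \ref{prop:old}, we have $\partial r_f\equiv0\pmod{\lambda^m}$, and $\mathsf tr_f$ is a unit multiple of $R_p'(1+p)r_f$. By Proposition \ref{prop:relation}, $\gamma$ kills this element modulo $\lambda^m$. So there is $u\in H^d_c(\Xb,\cO/\lambda^m)$ with $\alpha(u)=R_p'(1+p)r_f$.

Put $\zeta(a)=\langle u,a\rangle$ for $a\in H^d(\Xb,\cO)$. This has the stated value on $\beta(z)$. It vanishes on the image of $\tau-1=\eta\beta\alpha$, by \eqref{eq:adj} and the relation $\gamma\alpha=0$.
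\end{proof}

\section{Theta lifts}\label{sec:theta}
The function $\Phi_p$ depends on $p$, so a single non-zero Fourier coefficient of the theta lift does not control the right side of Theorem \ref{thm:rec}. We will show that a suitable Fourier--Jacobi coefficient of that side is the image of a fixed Siegel modular form under the Hecke operator $T(p)$.

Let $\sigma$ and $\pi$ be as in the introduction. Fix a non-zero $\cO$-valued $f\in\sigma^K$, and put $g=n-1$.

\subsection{Fourier--Jacobi coefficients}
Let $\Pi$ be the space of all forms $\sum_Ta_f(T,\varphi)e^{2\pi i\tr TZ}$, as $\varphi$ varies. Since $f$ generates $\sigma$, this is the $\Mp_{2n}(\A_f)$-module of holomorphic vectors in the theta lift of $\sigma$. The unramified components of $\sigma$ are tempered \cite{Car}. Hence the lifts of $\sigma$ to smaller metaplectic groups vanish, and $\Pi$ is cuspidal.

\begin{Lem}\label{lem:rallis}
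If $L(\frac12,\pi)\ne0$ then $\Pi\ne0$.
\end{Lem}
\begin{proof}
Each $\sigma_v$ has a unique extension to the full orthogonal group with non-zero lift to $\Mp_{2n}$. The product of the signs of these extensions is the global root number \cite{GS}, which is $1$. So the extensions form an automorphic representation. By the Rallis inner product formula \cite{GQT,Yam}, its cuspidal lift is non-zero because all local lifts and the central value are non-zero.
\end{proof}

For $t\in\Q_{>0}$ put
\[
\vartheta_{t,\varphi}(Z)=\sum_{T_1}a_f(\diag(t,T_1),\varphi)\,e^{2\pi i\tr T_1Z},
\]
where $T_1$ has size $g$. This is a linear combination of genus $g$ theta series of the spaces $x_1^\perp$ with $Q_0(x_1)=t$. These spaces are all isometric to one space $W$ of dimension $2n$. Let $\chi_W$ be its discriminant character.

By the theta decomposition of Jacobi forms \cite{Ike}, the Fourier--Jacobi coefficients of index $t$ of the elements of $\Pi$ form a module $\omega_t\otimes\Pi_t$ over the Jacobi group. Here $\omega_t$ is the Weil representation and $\Pi_t$ is the space of all $\vartheta_{t,\varphi}$. In particular, $\Pi_t$ is a representation of $\Sp_{2g}(\A_f)$ consisting of cusp forms of weight $g+1$.

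\begin{Lem}\label{lem:FJ}
Suppose that $\Pi\ne0$, and let $q$ be a good prime. For some $t$ of odd $q$-adic valuation, $\Pi_t$ has a non-zero vector fixed by $\Sp_{2g}(\Z_q)$.
\end{Lem}
\begin{proof}
Choose an irreducible submodule $\bigotimes_v\Pi_v\subset\Pi$. The factor $\Pi_q$ is a tempered principal series, and it is alone in its $L$-packet \cite{GS}. Fix $t_0\in\Q_q^\times$ of odd valuation. Choose also a tempered unramified representation of $\Sp_{2g}(\Q_q)$ that is alone in its $L$-packet.

By \cite{GGP,Ato}, every pair of tempered packets contains a pair with a non-zero Fourier--Jacobi functional of index $t_0$. So the local Fourier--Jacobi module $\omega_{t_0}\otimes\Pi_{q,t_0}$ has $\Pi_{q,t_0}^{\Sp_{2g}(\Z_q)}\ne0$. Choose $a\in\Pi_q$ whose image in this module is a non-zero element of $\omega_{t_0}\otimes\Pi_{q,t_0}^{\Sp_{2g}(\Z_q)}$.

The vector $a$ is fixed by a compact open subgroup $C$ of the factor $\GL_1$ in the Levi subgroup $\GL_1\times\Sp_{2g}$. So $a$ has the same property for every index $t\in t_0C^2$. Convolving $a$ with a Schwartz function on the centre of the Heisenberg group, we can make its image zero for $t\notin t_0C^2$ without changing it for $t\in t_0C^2$.

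A non-zero cusp form in $\bigotimes_v\Pi_v$ with $q$-component $a$ has a non-zero Fourier--Jacobi coefficient. Its index must lie in $t_0C^2$, and this index has the required property.
\end{proof}

\subsection{The operator \texorpdfstring{$T(p)$}{T(p)}}
Fix $t$ and $\varphi$. Choose $N$ such that all the theta series making up $\vartheta_{t,\varphi}$ have level $\Gamma(N)$. For $p\nmid N$, let $T(p)$ be the Hecke operator that sends $F(Z)$ to the trace of $F(Z/p)$ down to level $\Gamma(N)$. Powers of $p$ are $\ell$-adic units, so its normalisation will not matter.

\begin{Lem}\label{lem:Tp}
For almost all $p$ with $\chi_W(p)=-1$, the series
\[
\sum_{T_1}a_f(\diag(t,pT_1),\varphi^p\otimes\Phi_p)\,e^{2\pi i\tr T_1Z}
\]
equals $\pm2T(p)\vartheta_{t,\varphi}$ up to a power of $p$.
\end{Lem}
\begin{proof}
We may assume that $t$ is a $p$-adic unit and that $\varphi_p=\mathbf 1_{\Lambda_0^n}$. Let $x\in\Lambda_0^n$ have moment matrix $\diag(t,pT_1)$. The lattice $M=\Lambda_0\cap x_1^\perp$ is self-dual, and $M/pM$ is non-split. So the plane spanned by $\bar x_1$ and $\bv$ is split. Exactly two values of $\mu_1$, both non-zero, make $\bar x_1+\mu_1\bv$ isotropic. Orthogonality then forces $\mu_2=\dots=\mu_n=0$. Hence
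\[
\Phi_p(x)=2w(\bar x_2,\dots,\bar x_n).
\]

It remains to see that $T(p)$ replaces the constant function on $(M/pM)^g$ by a multiple of $w$. The form $\vartheta_{t,\varphi}(Z/p)$ is a combination of theta series for $p^{-1}Q_0$. On these, $\Gamma(N)$ acts through the Weil representation of $\Sp_{2g}(\F_p)$ on functions of $z\in\operatorname{Hom}(\F_p^g,M/pM)$. Up to sign and a power of $p$, the constant function is a translate of the delta function at $0$. We may therefore compute the trace of that delta function over the cosets of the Siegel parabolic.

These cosets are indexed by a subspace $J\subset\F_p^g$, of dimension $i$ say, and a symmetric matrix of size $g-i$. Since $M/pM$ is non-split, the partial Fourier transform of the delta function is $(-p^{-n})^{g-i}$ times the indicator function of $\{z|_J=0\}$. The sum over symmetric matrices imposes $Q_0(z)=0$ and contributes $p^{(g-i)(g-i+1)/2}$.

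Using $n=g+1$, we find that the trace is supported on $\{Q_0(z)=0\}$, where it equals $(-1)^gp^{-g(g+1)/2}$ times
\[
\sum_{J\subset\ker z}(-1)^ip^{i(i+1)/2}=\prod_{k=1}^{\dim\ker z}(1-p^k)=w(z).
\]
The first equality is the Gaussian binomial theorem.
\end{proof}

\begin{Prop}\label{prop:uniform}
Suppose that $\Pi\ne0$. After enlarging $E$, there are a rational number $t$, an $\cO$-valued function $\varphi$, an integer $c$, an open normal subgroup $\mathcal U\subset G_\Q$ and an element $\iota\in\ker\rho\cap\ker\chi_\ell$ with the following property. For almost all $p$ having a Frobenius element in $\iota\,\mathcal U$, there is a positive definite $T_1$ such that
\[
a_f(\diag(t,pT_1),\varphi^p\otimes\Phi_p)\notin\lambda^c.
\]
\end{Prop}
\begin{proof}
Apply Lemma \ref{lem:FJ} with a good prime $q\ne\ell$. Choose $\vartheta=\vartheta_{t,\varphi}\neq0$ in an irreducible submodule of $\Pi_t$ that is unramified at $q$. Weight $g+1$ is cohomological, so there is a continuous representation $r:G_\Q\to\GL_{2g+1}(\cO)$ attached to $\vartheta$ \cite[Cor.~V.1.7]{Sch}. It is unramified at $q$. For almost all $p$, the eigenvalues of $r(\Frob_p)$ are the standard Satake parameters $1,\beta_1^{\pm1},\dots,\beta_g^{\pm1}$.

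Let $\mathcal M$ be the lattice of cusp forms of weight $g+1$ and level $\Gamma(N)$ all of whose $\Sp_{2g}(\Z/N)$-translates have Fourier coefficients in $\cO$. It is stable under $\Sp_{2g}(\Z/N)$, and under $T(p)$ for $p\nmid N\ell$. A form is determined by its Fourier expansion. So there is $c_1$ such that, for every integer $s$, a form with all coefficients in $\lambda^{s+c_1}$ lies in $\lambda^s\mathcal M$. Choose $s$ with $\vartheta\notin\lambda^s\mathcal M$, and put $c=s+c_1$.

The Satake transform of $T(p)$ is the spin character, up to a power of $p$. Consequently, up to a power of $p$ and the action of an element of $\Sp_{2g}(\Z/N)$, the operator $T(p)^2$ multiplies $\vartheta$ by
\[
\prod_{j=1}^g(2+\beta_j+\beta_j^{-1})=\tfrac12\det(1+r(\Frob_p)).
\]
If $\bar r(\Frob_p)=1$ this is a unit. Then $T(p)\vartheta\notin\lambda^s\mathcal M$, so some coefficient of $T(p)\vartheta$ is not in $\lambda^c$.

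Put $\mathcal U=\ker\bar r\cap\ker\chi_W$. Since $t$ has odd valuation at $q$, the character $\chi_W$ is ramified at $q$, whereas $r$, $\rho$ and $\chi_\ell$ are not. Take $\iota$ in an inertia group at $q$ with $\chi_W(\iota)=-1$. Lemma \ref{lem:Tp} now gives the result.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The reciprocity law}
\begin{proof}[Proof of Theorem \ref{thm:rec}]
For $x\in L^\vee$ there is a unique $\mu\in\{0,\dots,p-1\}$ with $x+\mu p^{-1}x^\sharp\in L^\sharp$. As in \cite[\S4.5]{AGHM}, the cycle $Z(T,\varphi^p)$ is therefore the generic fibre of a finite unramified scheme over $\cX$, weighted by $\varphi^p$. This scheme classifies pairs $(x,\mu)$, where $x$ is an $n$-tuple of special quasi-endomorphisms orthogonal to $x^\sharp$, with moment matrix $T$, such that each $x_i^+=x_i+\mu_ip^{-1}x^\sharp$ is integral at $p$.

\'Etale locally, this scheme is the intersection of the $n$ divisors $\cZ(x_i^+)$. Take the cup product of their Chern classes with supports and push it forward; this is the derived special cycle of \cite{HM}. It is a class $c(T,\varphi^p)\in H^{2n}(\cX,\cO(n))$ extending the class of $Z(T,\varphi^p)$.

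Let $S$ be one of the two components attached to $h\in\fS$. The form on special quasi-endomorphisms is $p^{-1}Q_0$, so \eqref{eq:unif} and Proposition \ref{prop:degree} give
\[
\deg(c(T,\varphi^p)|_S)=\sum_{x\in V_0^n,\ Q_0(x)=pT}(\varphi^p\otimes\Phi_p)(h^{-1}x).
\]
Now put $c=\sum_ic(T_i,\varphi_i^p)$, and choose $z$ as in Lemma \ref{lem:residue}. By Corollary \ref{cor:zeta} and \eqref{eq:adj},
\[
\zeta(\AJ(Z)|_{I_p})=\pm\eta R_p'(1+p)\sum_Sf(S)\deg(c|_S)=\pm2\eta R_p'(1+p)\sum_ia_f(pT_i,\varphi_i^p\otimes\Phi_p).
\]
Dividing $\zeta$ by the unit $\pm2\eta$ gives $\zeta_f$.
\end{proof}

\subsection{Cohomology of the generic fibre}
Let $\mathbb T$ be the spherical Hecke algebra over $\cO$ at the good primes other than $p$ and $\ell$. Let $\fm\subset\mathbb T$ be the maximal ideal of $f$. We use the following results.
\begin{itemize}
\item \emph{Arthur's classification} \cite{Art,Ish,Shin}. Every discrete automorphic representation of an odd special orthogonal group has an Arthur parameter. In the cohomological case it has a Galois representation, which is a proper direct sum unless the parameter is a cuspidal representation. If the parameter is generic, the local components lie in its local $L$-packets. If it is cuspidal, every member of the global packet occurs exactly once.
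\item \emph{Generic vanishing} \cite{YZ}. If $\ell>2n$ and (iii) holds, then $H^i(\Xb,\cO/\lambda)_\fm=0$ for $i<d$, and $H^i_c(\Xb,\cO/\lambda)_\fm=0$ for $i>d$.
\item \emph{The congruence relation} \cite{Lee,Wu}. For almost all primes $v$, the action of $\Frob_v$ on $H^d_c(\Xb,E(n))$ is annihilated by the standard Hecke polynomial of degree $2n$.
\end{itemize}

\begin{Prop}\label{prop:coh}
Assume that $\ell>2n$ and that (i)--(iii) hold. Put $H=H^d(\Xb,\cO(n))_\fm$.
\begin{enumerate}
\item We have $H^i(\Xb,\cO)_\fm=0$ for $i\ne d$. Both $H$ and $H^1(\Q,H)$ are torsion free.
\item Every non-zero $G_\Q$-stable subspace of $H\otimes_\cO\overline\Q_\ell$ has $2n$ distinct Hodge--Tate weights.
\end{enumerate}
\end{Prop}
\begin{proof}
We first show that $\fm$ does not occur in the Borel--Serre boundary. If it did, it would come through the Satake transform from the mod $\ell$ cohomology of a proper Levi subgroup \cite[\S\S3--4]{NT}.

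Suppose that this Levi subgroup has a factor $\GL_1$. By class field theory and Chebotarev's theorem, there is then a character $\chi$ such that $\chi(g)$ is an eigenvalue of $\bar\rho(g)$ for every $g\in G_\Q$. This contradicts (ii).

The remaining Levi subgroup is $\GL_2\times\SO(2n-3)$, with the second factor definite. Eigensystems on a definite group lift to characteristic zero, so both factors have Galois representations. This makes $\bar\rho$ reducible, contradicting (i).

Generic vanishing now shows that $H^*(\Xb,\cO/\lambda)_\fm$ is concentrated in degree $d$. This gives (1), apart from the assertion about $H^1(\Q,H)$.

Since $H$ consists of inner cohomology, (i) implies that $H\otimes\overline\Q_\ell$ is a direct sum of eigenspaces $W_{\pi'}$. Here $\pi'$ runs over cuspidal parameters whose Galois representation $\rho'$ lifts $\bar\rho$. The members of the packet of $\pi'$ are discrete series at infinity, hence cuspidal, and they all occur once. So the $2n$ Hodge numbers of $W_{\pi'}$ are all equal, say to $k$. The same is then true of the multiplicities of its Hodge--Tate weights.

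By the congruence relation, every eigenvalue of $g\in G_\Q$ on $W_{\pi'}$ is an eigenvalue of $\rho'(g)$. Applying this to the element in (ii) gives $H^0(\Q,H/\lambda)=0$. Hence $H^1(\Q,H)$ is torsion free.

Let $\mathcal G$ be the Zariski closure of the image of $G_\Q$ on $W_{\pi'}^{\rm ss}\oplus\rho'$. The congruence relation holds on $\mathcal G$, so every weight of a maximal torus on $W_{\pi'}^{\rm ss}$ is a weight of $\rho'$. The Hodge--Tate cocharacter separates the $2n$ weights of $\rho'$, so each of them occurs $k$ times. Thus $W_{\pi'}^{\rm ss}\cong\rho'^{\,\oplus k}$ as representations of $\mathcal G^\circ$. Since $\rho'$ is irreducible, $\mathcal G$ permutes its $\mathcal G^\circ$-constituents transitively. Every irreducible $G_\Q$-constituent of $W_{\pi'}$ therefore contains all of them, which proves (2).
\end{proof}

\subsection{Non-vanishing of special cycles}
\begin{proof}[Proof of Theorem \ref{thm:nv}]
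By Lemma \ref{lem:rallis} we have $\Pi\ne0$. This is the only use of the $L$-value. Take $t,\varphi,c,\mathcal U,\iota$ from Proposition \ref{prop:uniform}.

For $g\in G_\Q$ write
\[
\det(U-\rho(g))=U^nR_g\bigl(U+\chi_\ell(g)/U\bigr).
\]
The polynomial $R_g$ depends continuously on $g$, and $R_{\Frob_p}=R_p$. By (iv) there is $g\in\iota\,\mathcal U$ such that $1$ is a simple eigenvalue of $\rho(g)$. Then $1+\chi_\ell(g)$ is a simple root of $R_g$. Let $c'$ be the $\lambda$-adic valuation of $R_g'(1+\chi_\ell(g))$, and put $m=c+c'$.

By Chebotarev's theorem, a set of primes $p$ of positive density has a Frobenius element in $\iota\,\mathcal U$ so close to $g$ that $R_p(1+p)\in\lambda^m$ and $R_p'(1+p)$ has valuation $c'$. For almost all of these primes, Proposition \ref{prop:uniform} gives a matrix $T=\diag(t/p,T_1)$ with
\[
R_p'(1+p)\,a_f(pT,\varphi^p\otimes\Phi_p)\notin\lambda^m.
\]

The image of $\mathbb T$ in $\operatorname{End}(H^*(\Xb,\cO)\oplus\cO f)$ is a finite $\cO$-algebra. Choose $e_\fm\in\mathbb T$ lifting its idempotent at $\fm$, and put
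\[
Z=e_\fm^2Z(T,\varphi^p)=Z(T,e_\fm^2\varphi^p).
\]
By Proposition \ref{prop:coh}, the cycle $e_\fm Z(T,\varphi^p)$ is already homologically trivial. So $Z$ is too, and $\AJ(Z)\in H^1(\Q,H)$. The operators in $\mathbb T$ are self-adjoint and $e_\fm f=f$, so replacing $\varphi^p$ by $e_\fm^2\varphi^p$ does not change the Fourier coefficient. Theorem \ref{thm:rec} shows that $\AJ(Z)\ne0$. By Proposition \ref{prop:coh}(1) it is not torsion.

Suppose that $Z$ is algebraically trivial in $\operatorname{CH}^n(X_{\overline\Q})\otimes E$. Then, over some number field $F$, it is a linear combination of images of divisors of degree zero on smooth projective curves $C$ under correspondences. So $\AJ(Z)|_{G_F}$ lies in the span of the images of the maps on Galois cohomology induced by $G_F$-equivariant maps
\[
H^1(\overline C,E(1))\longrightarrow H\otimes E.
\]
The $G_\Q$-translates of the images of these maps span a subrepresentation with at most two Hodge--Tate weights. Since $n\ge2$, this subrepresentation is zero by Proposition \ref{prop:coh}(2). Hence $\AJ(Z)|_{G_F}$ is torsion, and so is $\AJ(Z)$. This is a contradiction.
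\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:griff}]
We construct $\sigma$ with $\Pi\ne0$, together with a prime $\ell$ for which (i)--(iv) hold.

Choose an odd prime $r\equiv1\pmod{2n}$, and an odd prime $v$ of order $2n$ modulo $r$ at which $G_0$ is split. As in \cite{KLS}, the Weil group of $\Q_v$ has an irreducible symplectic representation $\phi_v$ of dimension $2n$ with finite image, on which inertia acts through a group of order $r$ without fixed vectors. Its packet is a single supercuspidal representation $\sigma_v$. By \cite{GS}, $\sigma_v$ is a quotient of the Schwartz space of $V_{0,v}^n$. Being supercuspidal, it is also a subrepresentation. Choose $\varphi_v\ne0$ in it.

Let $v'$ be another odd prime at which $G_0$ is split. Let $\Delta$ be the spherical Hecke operator with Satake transform $\prod_a(a-v')$, where $a$ runs over the roots of the dual group. It does not vanish on tempered representations, and these occur in the theta correspondence. So we may choose a non-zero spherical Schwartz function $\varphi_{v'}$ in the image of $\Delta$.

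By weak approximation there is a linearly independent tuple $x\in V_0^n$ with $\varphi_v(x)\varphi_{v'}(x)\ne0$. Put $T=Q_0(x)$. Choose the other components of $\varphi$ so that $x$ is the only rational tuple with moment matrix $T$ in its support. Then
\[
h\longmapsto\sum_{Q_0(x')=T}\varphi(h^{-1}x')
\]
is a non-zero automorphic form on $G_0$. It pairs non-trivially with some irreducible $\sigma$. This $\sigma$ has $\Pi\ne0$, has component $\sigma_v$ at $v$, and is not killed by $\Delta$.

The operator $\Delta$ kills every non-generic Arthur parameter, so the parameter of $\sigma$ is generic. Its localisation at $v$ is therefore $\phi_v$. Since $\phi_v$ is irreducible, the parameter is a cuspidal representation $\pi$. Conditions (i) and (ii) hold for large $\ell$ by local--global compatibility at $v$; for (ii), note that the image of inertia lies in the commutator subgroup. Condition (iii) holds for large $\ell$ with $g=\Frob_{v'}$.

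It remains to arrange (iv). The Hodge--Tate weights of $\rho$ are distinct, so by Chebotarev's theorem there is an unramified prime $s$ such that no quotient $a_i/a_j$, $i\ne j$, of the eigenvalues of $\Frob_s$ is a root of unity. All the $a_i$ have absolute value $s^{1/2}$, so any two of them are multiplicatively independent.

Take a large prime $\ell$ that splits completely in the field generated by the $a_i$ and the Hecke eigenvalues of $\pi$. Then $\rho$ is defined over $\Q_\ell$, and its image is open in its Zariski closure \cite{Bog}. This closure contains the split torus generated by a power of $\Frob_s$. The weights $\chi_1,\dots,\chi_{2n}$ of that torus are pairwise linearly independent. So the kernel of $\chi_1$ has $\Q_\ell$-points arbitrarily close to $1$ at which no other $\chi_j$ equals $1$. This proves (iv).

The proof of Theorem \ref{thm:nv} now gives an $E$-linear combination of special cycles that is homologically but not algebraically trivial. By comparison with Betti cohomology, it is an $E$-linear combination of homologically trivial rational combinations. One of these has infinite order in the Griffiths group.
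\end{proof}

\end{document}
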